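# Amenable groups with unique products are left-orderable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an amenable group has the unique product property if and only if it is left-orderable. It follows that the homotopy braid groups on three or more strands, which are torsion-free by a theorem of Graff, are not left-orderable and do not even have unique products. The proof is a weighted counting argument in Følner sets. We also construct a finitely presented group with unique products that is not diffuse, and torsion-free virtually nilpotent groups without unique products that satisfy Kaplansky's unit conjecture over every field.

## Introduction

Dehornoy proved in [Deh] that the braid group $B_n$ is left-orderable. This explains at once why $B_n$ has no torsion, and why its group algebras have no zero divisors and no non-trivial units. One may ask how much of this survives in quotients. Answering a question of Lin, Linnell and Schick [LS] showed that $B_n$ has many torsion-free virtually nilpotent quotients. Graff [Gra], extending work of Humphries [Hum], found an explicit one for every $n$: the group $hB_n$ of braids up to link-homotopy. He left open whether $hB_n$ is left-orderable.

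This belongs to an older problem, which goes back to Higman [Hig]: what lies between orderability and torsion-freeness? The standard conditions, recalled in Section 1, form a chain:

$$
\begin{gathered}
\text{locally indicable}\ \Rightarrow\ \text{left-orderable}\ \Rightarrow\ \text{diffuse}\\
\Rightarrow\ \text{unique products}\ \Rightarrow\ \text{trivial units}\ \Rightarrow\ \text{torsion-free}.
\end{gathered}
$$

The first, second and last implications are strict, by work of Bergman [Ber], Dunfield [KR, Appendix] and Gardam [Gar]. To our knowledge, the converses of the other two have remained undecided. Whether unique products imply diffuseness is asked in [KR], and Gardam notes that the unit conjecture had only ever been proved through unique products.

For amenable groups, Witte Morris [WM] showed that left-orderability implies local indicability, and Linnell and Witte Morris [LWM] showed that diffuseness already does. The unique product property has been harder to decide, even for virtually abelian groups. Its failure has been established by small cancellation [RS] or by exhibiting particular finite sets [Pro, Car]. Our main result decides it for all amenable groups.

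**Theorem** (Theorem 2.4). *An amenable group has unique products if and only if it is left-orderable.*

Thus a virtually polycyclic group has unique products exactly when it is poly-$\mathbb Z$. We also obtain a strong negative answer to Graff's question: for $n\ge3$, the group $hB_n$ does not have unique products (Corollary 2.7). For $n\geq5$, neither does any non-cyclic amenable quotient of $B_n$.

We then show that both remaining implications of the chain are strict.

**Theorem** (Theorem 3.4). *There is a finitely presented group that has unique products and is not diffuse.*

**Theorem** (Theorem 4.6). *There are torsion-free virtually nilpotent groups without unique products whose group algebras, over every field, have only trivial units.*

The main theorem rests on a coincidence of two thresholds. A finite set in which every point has more than half of its Cayley graph neighbours violates the unique product property. A Følner set, by the usual removal of vertices of small degree, contains a subset in which every point has almost half of them. With suitable weights on the generators, any failure of diffuseness closes the gap.

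Section 1 collects the background. Section 2 proves the main theorem and applies it to braids. Section 3 treats the second theorem, using an action on a tree. Section 4 treats the third, using a convexity property of divisors.

## 1. Preliminaries

We recall the properties in the chain above, and then what we need about homotopy braids.

### 1.1. Orders, extreme elements and unique products

**Definition 1.1.** Let $G$ be a group.

- $G$ is *locally indicable* if each non-trivial finitely generated subgroup maps onto $\mathbb Z$.
- $G$ is *left-orderable* if it has a total order invariant under left multiplication.
- An element $r$ of a finite set $R\subset G$ is *extreme* if there is no $s\ne1$ with $rs\in R$ and $rs^{-1}\in R$. A *ravel* is a non-empty finite set with no extreme element. The group $G$ is *diffuse* if it contains no ravel.
- For finite $A,B\subset G$, an element of $AB$ is a *unique product* if it equals $ab$ for exactly one pair $(a,b)\in A\times B$. The group $G$ *has unique products* if such an element exists whenever $A$ and $B$ are non-empty.
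- $G$ *has trivial units* if, for every field $k$, each unit of $k[G]$ is a scalar multiple of an element of $G$.

Diffuse groups were introduced by Bowditch [Bow], whose definition is equivalent to this one by [LWM]. The word ravel comes from [KR].

Locally indicable groups are left-orderable [BH]. In a left-ordered group, the maximum and the minimum of a finite set are extreme. An extreme element of $AB$ is a unique product: if $ab=a'b'$ with $a'=as$, then $AB$ contains $a'b=ab\,(b^{-1}sb)$ and $ab'=ab\,(b^{-1}sb)^{-1}$. Groups with unique products have trivial units [Str]. They are torsion-free, as one sees by taking for $A=B$ a finite subgroup.

We use amenability in Følner's form. For every finite $E\subset G$ and every $\varepsilon>0$, there is a non-empty finite $\Phi\subset G$ with

$$
|\Phi\cap\Phi g^{-1}|\ge(1-\varepsilon)|\Phi|\qquad\text{for all }g\in E. \tag{1}
$$

**Theorem 1.2** ([LWM]). *A diffuse amenable group is locally indicable.*

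A subgroup of a left-ordered group is *convex* if it contains every element lying between two of its elements. Its left cosets are then convex too. A subgroup is *relatively convex* if it is convex for some left order. This property is invariant under conjugation.

### 1.2. Homotopy braids

Let $\sigma_1,\dots,\sigma_{n-1}$ be the Artin generators of $B_n$, and let $P_n$ be the pure braid group. The *homotopy braid group* $hB_n$ is the quotient of $B_n$ by deformations in which each strand may cross itself but no other strand [Gol]. It maps onto the symmetric group $S_n$, and the kernel is the image of $P_n$. This kernel is nilpotent [HL], so $hB_n$ is amenable.

## 2. Proof of left-orderability

The proof has two steps. We first give a degree condition that rules out unique products. We then show that, in the presence of a ravel, every sufficiently invariant finite set has a subset satisfying this condition.

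### 2.1. A majority criterion

Fix $s_1,\dots,s_m\in G$ such that the $2m$ elements $s_i^{\pm1}$ are distinct, and let $S$ be the set of these elements. Give $s_i$ and $s_i^{-1}$ the weight $2^{i-1}$. The total weight of $S$ is $2W$, where $W=2^m-1$. For a finite set $X\subset G$ and $x\in X$, let $\deg_X(x)$ be the total weight of the elements $s\in S$ such that $xs\in X$.

**Lemma 2.1.** *If $\deg_X(x)>W$ for every $x\in X$, then $XX^{-1}$ contains no unique product.*

*Proof.* Let $x,y\in X$. The sets $\{s\in S: xs\in X\}$ and $\{s\in S: ys\in X\}$ each carry more than half of the total weight, so they share an element $s$. Then $xy^{-1}=(xs)(ys)^{-1}$, and $xs\neq x$. ∎

The weights were chosen so that the following holds.

**Lemma 2.2.** *If $xs_i$ and $xs_i^{-1}$ both lie in $X$ for some $i$, then $\deg_X(x)\ne W$.*

*Proof.* Let $c_j\in\{0,1,2\}$ be the number of elements of $\{xs_j,xs_j^{-1}\}$ in $X$. Then
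$$\deg_X(x)-W=\sum_j(c_j-1)2^{j-1}.$$
The $i$-th term is non-zero. In absolute value, the last non-zero term exceeds the sum of all earlier terms. ∎

### 2.2. A counting argument

Suppose that $G$ is torsion-free and contains a ravel $R$. After a left translation, we may assume $1\in R$. Choose $s_1,\dots,s_m$ as above so that, for each $r\in R$, some $i$ satisfies $rs_i,\,rs_i^{-1}\in R$. The same elements then serve for every left translate $gR$.

**Proposition 2.3.** *Let $\Phi$ be a non-empty finite set satisfying (1) for $E=R\cup S$ and some $\varepsilon<1/(2^m|R|)$. Then $\Phi$ has a non-empty subset $X$ such that $XX^{-1}$ contains no unique product.*

*Proof.* Suppose not. By Lemma 2.1, every non-empty $X\subset\Phi$ has an element of degree at most $W$. Removing such elements one at a time, we enumerate $\Phi=\{x_1,\dots,x_N\}$ so that

$$
d_k:=\deg_{\{x_k,\dots,x_N\}}(x_k)\le W\qquad\text{for all }k.
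$$

Each pair $\{x,xs_i\}\subset\Phi$ contributes $2^{i-1}$ to exactly one $d_k$, namely that of its earlier element. Hence

$$
\sum_k d_k=\sum_i2^{i-1}\,|\Phi\cap\Phi s_i^{-1}|\ \ge\ (1-\varepsilon)WN.
$$

Call $x_k$ *deficient* if $d_k<W$. Since the $d_k$ are integers, there are at most $\varepsilon WN$ deficient elements.

Now let $gR\subset\Phi$, and let $x_k$ be the first element of $gR$ in the enumeration. For some $i$, both $x_ks_i$ and $x_ks_i^{-1}$ lie in $gR$, and so come after $x_k$. By Lemma 2.2, $x_k$ is deficient.

By (1), at least $(1-|R|\varepsilon)N$ elements $g$ satisfy $gR\subset\Phi$. A given element lies in $gR$ for only $|R|$ values of $g$. Therefore

$$
(1-|R|\varepsilon)N\le|R|\,\varepsilon WN.
$$

This says $2^m|R|\varepsilon\ge1$, a contradiction. ∎

We can now prove the main theorem.

**Theorem 2.4.** *For an amenable group $G$, the following are equivalent:*

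1. *$G$ has unique products;*
2. *$G$ is diffuse;*
3. *$G$ is left-orderable;*
4. *$G$ is locally indicable.*

*Proof.* The implications $4\Rightarrow3\Rightarrow2\Rightarrow1$ hold in every group, and $2\Rightarrow4$ is Theorem 1.2. Assume 1. Then $G$ is torsion-free. If it contained a ravel, amenability would provide a set $\Phi$ as in Proposition 2.3, contradicting 1. So $G$ is diffuse. ∎

**Corollary 2.5.** *A group containing a non-trivial finitely generated amenable subgroup with finite abelianization does not have unique products. A virtually polycyclic group has unique products if and only if it is poly-$\mathbb Z$.*

*Proof.* The subgroup in the first statement is not locally indicable. For the second, poly-$\mathbb Z$ groups are locally indicable. Conversely, a locally indicable virtually polycyclic group is poly-$\mathbb Z$, by induction on the Hirsch length. ∎

### 2.3. Quotients of braid groups

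The next lemma supplies the subgroup needed to apply Corollary 2.5.

**Lemma 2.6.** *Let $n\ge3$, and let $Q$ be a non-cyclic quotient of $B_n$ in which the image of $P_n$ is nilpotent. Then $Q$ has a non-trivial two-generator subgroup with finite abelianization.*

*Proof.* In $Q$, put $x_k=\sigma_1^k\sigma_2\sigma_1^{-k-1}$ for $k\in\mathbb Z$, and let $\Gamma$ be the subgroup they generate. The braid relation gives $x_{k+1}=x_kx_{k+2}$, so $x_0$ and $x_1$ generate $\Gamma$. If $x_0=1$, then $\sigma_1=\sigma_2$, and the braid relations make all the $\sigma_i$ equal. As $Q$ is not cyclic, $\Gamma$ is non-trivial.

Conjugation by $\sigma_1$ induces an automorphism $t$ of $H_1(\Gamma;\mathbb Q)$, and $t^2-t+1=0$. The braids $\sigma_1^2$ and $x_0^3$ are pure. So some iterated commutator $[\sigma_1^2,[\sigma_1^2,\dots,[\sigma_1^2,x_0^3]\cdots]]$ is trivial in $Q$. This gives $3(t^2-1)^N[x_0]=0$ for some $N$. The polynomials $t^2-1$ and $t^2-t+1$ are coprime. Hence $[x_0]=0$, and then $[x_1]=t[x_0]=0$. ∎

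**Corollary 2.7.** *For $n\ge3$, the group $hB_n$ does not have unique products. In particular, it is neither diffuse nor left-orderable. For $n\ge5$, the same holds for every non-cyclic amenable quotient of $B_n$.*

*Proof.* For $hB_n$, combine Lemma 2.6 and Corollary 2.5. For $n\ge5$, the commutator subgroup of $B_n$ is finitely generated and perfect [GL]. Its image in a non-cyclic quotient is non-trivial, so Corollary 2.5 applies again. ∎

**Remark 2.8.** That $hB_n$ is not left-orderable follows already from Lemma 2.6 and [WM]. It is the failure of unique products that requires Theorem 2.4.

## 3. Unique products without diffuseness

This section shows that the equivalence of 1 and 2 in Theorem 2.4 fails for general groups. We define a group, exhibit a ravel in it, and then find unique products using its Bass–Serre tree.

### 3.1. The group and its ravel

With indices in $\mathbb Z/4$, let

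$$
U=\big\langle\, v_i,\ s_i\ \big|\ [v_i,v_j]=1,\quad s_iv_is_i^{-1}=v_i^{-1},\quad s_i^2=v_{i+1}v_{i+2}\,\big\rangle .
$$

Let $H\cong\mathbb Z^4$ have basis $v_1,\dots,v_4$. Put $u_i=v_{i+1}v_{i+2}$ and $C_i=\langle u_i,v_i\rangle\subset H$. The four generators of $C_1$ and $C_2$ generate $H$, and so do those of $C_1$ and $C_3$. By cyclic symmetry,

$$
H=C_i\times C_j\qquad\text{whenever }i\ne j. \tag{2}
$$

Let $F_i=\langle s_i,v_i\mid s_iv_is_i^{-1}=v_i^{-1}\rangle$ be the Klein bottle group. It is left-orderable and contains $C_i=\langle s_i^2,v_i\rangle$ with index two. Then $U$ is obtained by amalgamating each $F_i$ with $H$ along $C_i$. In particular, $H$ and the $F_i$ embed in $U$.

**Lemma 3.1.** *The set $R=\{1\}\cup\{s_i^{\pm1},\,u_i^{\pm1},\,v_i^{\pm2}: i\in\mathbb Z/4\}$ is a ravel.*

*Proof.* An element $r$ is not extreme if some $r'\in R\setminus\{r\}$ satisfies $r''=r\,r'^{-1}r\in R$. Indeed, $s=r^{-1}r'$ gives $rs=r'$ and $rs^{-1}=r''$. The following triples $(r,r',r'')$ cover all cases:

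$$
(1,\,s_1,\,s_1^{-1}),\qquad(s_i^{\pm1},\,1,\,u_i^{\pm1}),\qquad(u_i^{\pm1},\,v_{i+1}^{\pm2},\,v_{i+2}^{\pm2}),\qquad(v_i^{\pm2},\,s_i,\,s_i^{-1}).\qquad∎
$$

### 3.2. Centres in trees

Our trees are simplicial, with positive edge lengths. A *direction* at a point $c$ is a component of the complement of $c$. A non-empty finite set $Y$ has a unique *centre*, the point minimizing the largest distance to $Y$. This minimum is the *radius*. The centre lies in the convex hull of $Y$. If $|Y|\ge2$, it is the only point from which the farthest elements of $Y$ lie in at least two directions.

Choosing points at maximal distance to obtain unique products is an idea of Delzant [Del], developed in [Bow]. The following lemma locates the only place where this method can fail in a tree.

**Lemma 3.2.** *Let $G$ act isometrically on a tree with left-orderable point stabilizers, and let $o$ be a point of the tree. Let $P,Q\subset G$ be non-empty finite sets such that $P^{-1}Q$ contains no unique product. Then $Po$ has positive radius, and at its centre $c$ there is a direction whose stabilizer is not relatively convex in $G_c$.*

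*Proof.* Let $c_P,c_Q$ be the centres of $Po$ and $Qo$, and let $r_P,r_Q$ be the radii. Put $S=G_{c_P}\cap G_{c_Q}$. Call $(p,q)\in P\times Q$ *aligned* if

$$
d(po,qo)=r_P+d(c_P,c_Q)+r_Q .
$$

In that case $[po,qo]$ passes through $c_P$ and $c_Q$, at distances $r_P$ and $r_Q$ from its respective ends. An aligned pair $(p_0,q_0)$ exists, because a set of positive radius has farthest points in two directions from its centre.

If $(p,q)$ is aligned and $(tp,tq)\in P\times Q$, then $(tp,tq)$ is aligned too. As $t$ maps one segment onto the other, it fixes $c_P$ and $c_Q$. Thus $t\in S$.

Put $A=\{a\in S:ap_0\in P\}$ and $B=\{b\in S:bq_0\in Q\}$. Suppose that $a^{-1}b$ is a unique product of $A^{-1}B$ and that $(p,q)=(ap_0,bq_0)$ is aligned. Any other expression of $p^{-1}q$ has the form $(tp)^{-1}(tq)$ with $t\neq1$. Then $t\in S$, so $ta\in A$ and $tb\in B$, contrary to uniqueness. Hence $p^{-1}q$ is a unique product of $P^{-1}Q$, against the hypothesis. So no unique product of $A^{-1}B$ gives an aligned pair.

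If $c_P\ne c_Q$, or if one of the radii is zero, then every pair $(ap_0,bq_0)$ is aligned. This is impossible, since $S$ is left-orderable. Therefore $c_P=c_Q=c$, both radii are positive, and $S=G_c$.

Let $e\ne f$ be the directions of $p_0o$ and $q_0o$ at $c$. The pair $(ap_0,bq_0)$ is aligned unless $a^{-1}b$ lies in
$$J=\{g\in S:gf=e\}.$$
Suppose that the stabilizer $S_f$ is convex for a left order on $S$. The set $J$ is empty or a left coset of $S_f$, so it is convex. The maximum and the minimum of $A^{-1}B$ are unique products, so both lie in $J$. Since $1\in A^{-1}B$, it follows that $1\in J$, contradicting $e\ne f$. ∎

We will apply this lemma to a tree with the following vertex groups.

**Lemma 3.3.** *The group $H_i=H*_{C_i}F_i$ is left-orderable, and $C_j$ is relatively convex in $H_i$ for every $j\ne i$.*

*Proof.* By (2), $H_i$ is generated by $s_i$, $v_i$ and $C_j$. The defining relations, besides those of $C_j$, say that $s_i$ inverts $v_i$ and that $s_i^2$ and $v_i$ commute with $C_j$. Hence

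$$
H_i=N\rtimes\langle s_i\rangle,\qquad N=\langle v_i\rangle\times(C_j*C_j'),
$$

where $s_i$ inverts $v_i$ and exchanges $C_j$ with its copy $C_j'$.

The group $N$ has a total order invariant on both sides, since free products preserve this property [Vin]. Write $N=N_0\rtimes C_j$, where $N_0$ is the kernel of the retraction killing $v_i$ and $C_j'$. For $n\in N_0$ and $c\in C_j$, declare $nc$ positive if $n>1$, or if $n=1$ and $c>1$. The order on $N_0$ is invariant under conjugation, so this defines a left order on $N$, in which $C_j$ is convex. Extend it lexicographically using $H_i\to\mathbb Z$, so that $N$ is convex in $H_i$. ∎

**Theorem 3.4.** *The group $U$ has unique products and is not diffuse.*

*Proof.* By Lemma 3.1, $U$ is not diffuse. Suppose that $P^{-1}Q$ contains no unique product, with $P$ and $Q$ finite and non-empty.

Let $T$ be the Bass–Serre tree of $U$, and let $o$ be the vertex fixed by $H$. The edges of $T$ have four types, corresponding to the $C_i$. Each vertex of type $F_i$ has valence two. Assign any positive lengths to the four edge types. All point stabilizers are left-orderable.

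At an interior point of an edge, the stabilizer fixes both directions. At a vertex of type $H$, the stabilizers of directions are direct factors by (2), hence relatively convex. By Lemma 3.2, the centre of $Po$ is therefore a vertex of some type $F_j$, whatever the lengths.

Let $z$ be the centre when all lengths equal $1$, and let $F_i$ be its type. Now give the edges of type $i$ a length $\tau\in(0,1]$. The convex hull of $Po$ contains finitely many vertices of types $F_j$. Such a vertex is the centre exactly when the largest distances to $Po$ on its two sides agree, which is a closed condition on $\tau$. These conditions partition $(0,1]$ into finitely many closed sets. By connectedness, $z$ is the centre for every $\tau\in(0,1]$.

By continuity, the largest distances on the two sides of $z$ still agree at $\tau=0$. Let $\bar T$ be the tree obtained by collapsing the edges of type $i$, and let $\bar z$ and $\bar o$ be the images of $z$ and $o$. Each direction at $\bar z$ comes from only one side of $z$. Hence $\bar z$ is the centre of $P\bar o$.

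The point stabilizers of $\bar T$ are conjugates of $H_i$, $F_j$ and $C_j$ with $j\ne i$, and they are left-orderable. The stabilizer of $\bar z$ is a conjugate of $H_i$. In it, the stabilizer of every direction is relatively convex by Lemma 3.3. This contradicts Lemma 3.2. ∎

## 4. Trivial units without unique products

Theorem 2.4 provides many groups without unique products. We now prove the unit conjecture for an infinite family of them.

### 4.1. The groups and a factorization of units

For $M=\begin{pmatrix}p&q\\ r&s\end{pmatrix}\in GL_2(\mathbb Z)$, let $G=G_M$ have generators $a,b,x,y$ and relations

$$
[x,y]=1,\quad a^2=x,\quad a^{-1}ya=y^{-1},\quad b^2=x^py^q,\quad b^{-1}(x^ry^s)b=(x^ry^s)^{-1}.
$$

This is an amalgam of two Klein bottle groups along $A=\langle x,y\rangle\cong\mathbb Z^2$, which has index two in each. So $G$ is torsion-free, $A$ is normal, and $G/A$ is infinite dihedral. By a *word* we mean an alternating word in $a$ and $b$, possibly empty. The words form a transversal for $A$ in $G$.

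Define $\phi_a,\phi_b:A\to\mathbb Z$ by

$$
\phi_a(x)=1,\quad\phi_a(y)=0,\qquad\phi_b(x^py^q)=1,\quad\phi_b(x^ry^s)=0 .
$$

They are invariant under conjugation by $a$ and $b$ respectively. Moreover $\phi_a(b^2)=p$ and $\phi_b(a^2)=\pm s$. We assume from now on that $ps\ne0$. The setting is symmetric in $a$ and $b$, and each lemma below also holds with these letters exchanged.

Fix a field $k$. The Laurent polynomial ring $R=k[A]$ has unique factorization. Let $L$ be its field of fractions, and write $f^g=g^{-1}fg$ for $f\in L$ and $g\in G$. The algebra $k[G]$ is contained in the crossed product

$$
\mathcal L=\bigoplus_{g\text{ a word}}gL,
$$

which we view as a right $L$-vector space. It has subrings $\mathcal D_a=L\oplus aL$ and $\mathcal D_b=L\oplus bL$.

A *divisor* is an integer combination of height-one primes of $R$. Every divisor is $\operatorname{div}f$ for some $f\in L^\times$, unique up to a unit of $R$. For $\psi:A\to\mathbb Z$ and $0\ne f\in R$, let $\deg_\psi f$ be the maximum of $\psi$ on the support of $f$. This degree is additive on products and extends to $L^\times$. The *width*

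$$
w_\psi(f)=\deg_\psi f+\deg_{-\psi}f
$$

depends only on $\operatorname{div}f$. It is additive, and non-negative on effective divisors. We write $w_a=w_{\phi_a}$ and $w_b=w_{\phi_b}$. Note that $w_a(\Delta^a)=w_a(\Delta)$ for every divisor $\Delta$.

The hypothesis $ps\neq0$ is used only in the next lemma.

**Lemma 4.1.** *If $\Delta\ge0$ and $\Delta^b=\Delta$, then $w_a(\Delta)\ge w_b(\Delta)$.*

*Proof.* Put $\psi(g)=\phi_a(g^b)$. Then $w_\psi(\Delta)=w_a(\Delta)$. Evaluating on the basis $x^py^q,\ x^ry^s$ shows that $\phi_a+\psi=2p\,\phi_b$. The width of a polynomial is subadditive in the homomorphism. Hence $2|p|\,w_b(\Delta)\le2w_a(\Delta)$, and $|p|\ge1$. ∎

For $\xi=\alpha+a\beta\in\mathcal D_a$ with $\beta\ne0$, put $\gamma=\alpha/\beta$ and

$$
n(\xi)=\gamma\gamma^a-a^2\in L .
$$

**Lemma 4.2.** *We have $n(\xi)\ne0$ and $w_a(n(\xi))\ge0$. If $\alpha\ne0$, then the numerator of $n(\xi)$, written in lowest terms, has $w_a>0$.*

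*Proof.* If $\alpha=0$, then $n(\xi)=-a^2$ and there is nothing to prove. Otherwise write $\deg_\pm=\deg_{\pm\phi_a}$. The integer $\deg_\pm(\gamma\gamma^a)=2\deg_\pm\gamma$ is even, whereas $\deg_\pm(a^2)=\pm1$. So $n(\xi)\ne0$, and

$$
\deg_\pm n(\xi)=\max\big(\deg_\pm(\gamma\gamma^a),\ \pm1\big).
$$

Adding the two equalities gives $w_a(n(\xi))\ge0$.

Write $n(\xi)=f/g$ with $f,g\in R$, and suppose that $w_a(f)=0$. Then $w_a(g)=0$ and $w_a(n(\xi))=0$. This forces $\deg_\pm(\gamma\gamma^a)<\pm1$ for both signs, so $w_a(\gamma\gamma^a)<0$. But $\gamma\gamma^a=(f+a^2g)/g$ has non-negative width, a contradiction. ∎

In the basis $(1,a)$ of $\mathcal D_a$, left multiplication by $\xi$ has matrix

$$
\begin{pmatrix}\alpha&a^2\beta^a\\ \beta&\alpha^a\end{pmatrix},\qquad\text{with determinant }\beta\beta^a\,n(\xi)\ne0. \tag{3}
$$

Thus $\mathcal D_a$ is a division ring, and so is $\mathcal D_b$.

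The following factorization goes back to Cohn [Coh], and was applied to the unit conjecture by Craven and Pappas [CP]. We include its short proof.

**Lemma 4.3.** *Every unit of $\mathcal L$ is a product of non-zero elements of $\mathcal D_a$ and $\mathcal D_b$.*

*Proof.* The *length* of an element is the largest length of a word occurring in it. Let $u$ be a unit of length $m\ge1$. Its inverse has some length $m'\ge1$.

Suppose that both words of length $m$ occur in $u$. One of them, followed by a word of length $m'$ occurring in $u^{-1}$, is alternating. The resulting word of length $m+m'$ arises from no other pair, so it occurs in $uu^{-1}=1$, which is absurd.

So only one word of length $m$ occurs, say $ga$. Write $u=g\xi+u'$, where $0\ne\xi\in\mathcal D_a$ and neither $g$ nor $ga$ occurs in $u'$. Every word occurring in $u'$ has length at most $m-2$, or has length $m-1$ and ends in $a$. Hence $u\xi^{-1}=g+u'\xi^{-1}$ has length less than $m$, and we conclude by induction. ∎

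### 4.2. An inequality between divisors

We attach two effective divisors to each unit $\eta$ of $\mathcal L$. They measure how far the right module $\Lambda=\eta\,k[G]$ is from splitting along the words.

A *cut* is a decomposition $\mathcal L=V\oplus V'$ into right $L$-subspaces, one containing all sufficiently long words ending in $a$, and the other all sufficiently long words ending in $b$. Consider the right $R$-module

$$
\Lambda\big/\big((\Lambda\cap V)+(\Lambda\cap V')\big).
$$

It is a torsion module, because $\Lambda$ spans $\mathcal L$ over $L$. It is finitely generated, because $\eta g$ lies in $V$ or $V'$ for all long words $g$. The *divisor of the cut* is the effective divisor whose coefficient at $\mathfrak p$ is the length of the localization of this module at $\mathfrak p$.

Let $V_a$ and $V_b$ be the spans of the non-empty words ending in $a$ and in $b$. Define $h_a(\eta)$ and $h_b(\eta)$ to be the divisors of the cuts

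$$
(V_b\oplus L)\oplus V_a\qquad\text{and}\qquad V_b\oplus(L\oplus V_a)
$$

respectively.

**Lemma 4.4.** *These divisors have the following properties.*

1. *If $\eta$ is a unit of $k[G]$, then $h_a(\eta)=h_b(\eta)=0$.*
2. *If $0\ne\xi\in\mathcal D_a$, then $h_b(\xi\eta)=h_b(\eta)$.*
3. *We have $h_b(\eta)^b=h_b(\eta)$.*

*Proof.* In the first case $\Lambda=k[G]$, which splits along both cuts. For the second, left multiplication by $\xi$ preserves $V_b$ and $L\oplus V_a$. For the third, right multiplication by $b$ is semilinear, preserves $\Lambda$, and exchanges $V_b$ with $L\oplus V_a$. ∎

The key step is to control the change in $h_a$ under multiplication by $\mathcal D_a$.

**Lemma 4.5.** *For $\xi\in\mathcal D_a\setminus L$ and every unit $\eta$ of $\mathcal L$,*

$$
h_a(\xi\eta)+h_a(\eta)\ \ge\ h_b(\eta)+h_b(\eta)^a+\operatorname{div}n(\xi).
$$

*Proof.* Put $V'=V_b$, $\Pi=L\oplus aL$ and $V''=V_b\,a$. Then $\mathcal L=V'\oplus\Pi\oplus V''$, and left multiplication by $\xi$ preserves each summand. Consider the following vectors of $\Pi$:
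$$e_1=1,\qquad e_2=a,\qquad f_1=\xi,\qquad f_2=\xi a.$$
For the module $\Lambda=\xi\eta\,k[G]$, we have four cuts and their divisors.

| Cut | Divisor |
|---|---|
| $(V'\oplus e_1L)\oplus(e_2L\oplus V'')$ | $h_a(\xi\eta)$ |
| $(V'\oplus f_1L)\oplus(f_2L\oplus V'')$ | $h_a(\eta)$ |
| $V'\oplus(\Pi\oplus V'')$ | $h_b(\eta)$ |
| $(V'\oplus\Pi)\oplus V''$ | $h_b(\eta)^a$ |

The first line is the definition. The second and third follow by multiplying on the left by $\xi^{-1}$. The fourth follows from the third by multiplying on the right by $a$.

Fix a height-one prime $\mathfrak p$, with valuation $v$, and localize $\Lambda$ at $\mathfrak p$. The module
$$\bar\Lambda=\Lambda\big/\big((\Lambda\cap V')+(\Lambda\cap V'')\big)$$
is finitely generated over the discrete valuation ring $R_{\mathfrak p}$. Projection to $\Pi$ maps it onto a lattice, with torsion kernel. For $m,m'\in\Lambda$, let $[m,m']$ be the determinant of their projections in the basis $(e_1,e_2)$. There is then a constant $\kappa$ such that

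$$
\operatorname{length}\big(\bar\Lambda/\langle m,m'\rangle\big)=v([m,m'])+\kappa\qquad\text{whenever }[m,m']\ne0 .
$$

The quotient of $\Lambda\cap(V'\oplus e_1L)$ by $\Lambda\cap V'$ is a non-zero finitely generated submodule of a line, so it is cyclic. Let $m_1$ represent a generator. Choose $m_1'\in\Lambda\cap(V'\oplus f_1L)$ in the same way. Likewise, choose generators $m_2\in\Lambda\cap(e_2L\oplus V'')$ and $m_2'\in\Lambda\cap(f_2L\oplus V'')$ modulo $\Lambda\cap V''$.

The coefficients at $\mathfrak p$ of the first two divisors in the table are exactly

$$
v([m_1,m_2])+\kappa\qquad\text{and}\qquad v([m_1',m_2'])+\kappa .
$$

Since $m_2,m_2'\in\Pi\oplus V''$ and $m_1,m_1'\in V'\oplus\Pi$, those of the last two are at most

$$
v([m_2,m_2'])+\kappa\qquad\text{and}\qquad v([m_1,m_1'])+\kappa .
$$

Both determinants here are non-zero, because $\xi\notin L$. So the coefficient at $\mathfrak p$ of $h_a(\xi\eta)+h_a(\eta)-h_b(\eta)-h_b(\eta)^a$ is at least the valuation of

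$$
\frac{[m_1,m_2]\,[m_1',m_2']}{[m_1,m_1']\,[m_2,m_2']}
=\frac{[e_1,e_2]\,[f_1,f_2]}{[e_1,f_1]\,[e_2,f_2]}
=-a^{-2}\,n(\xi).
$$

The first equality holds because the ratio is unchanged when any of the four vectors is rescaled. The second follows from (3). As $a^2$ is a unit of $R$, the lemma follows. ∎

We can now prove the last theorem.

**Theorem 4.6.** *If $ps\ne0$, then $G_M$ has trivial units. If moreover $r\ne0$, then $G_M$ does not have unique products. Both conclusions hold for the torsion-free virtually nilpotent group*

$$
\langle\, a,b,y\mid a^2=b^2,\quad a^{-1}ya=y^{-1},\quad b^{-1}yb=a^{-4}y^{-1}\,\rangle .
$$

*Proof.* Let $u$ be a unit of $k[G]$. If $u\in L$, then $u$ and $u^{-1}$ lie in $R$, so $u$ is trivial. Otherwise, a shortest factorization given by Lemma 4.3 has the form

$$
u=\xi_m\cdots\xi_1,\qquad\xi_j\in\mathcal D_{c_j}\setminus L,
$$

where the letters $c_j\in\{a,b\}$ alternate. We argue by induction on $m$.

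Extend the sequence $c_j$ alternately to $j=0$ and $j=-1$. Put $\eta_j=\xi_j\cdots\xi_1$ and $\eta_0=1$, and set

$$
\Delta_j=h_{c_j}(\eta_j)\quad(1\le j\le m),\qquad\Delta_0=\Delta_{-1}=0 .
$$

By Lemma 4.4, $h_{c_j}(\eta_{j-1})=\Delta_{j-2}$ for $1\le j\le m$. Lemma 4.5 therefore gives

$$
\Delta_j+\Delta_{j-2}\ \ge\ \Delta_{j-1}+\Delta_{j-1}^{\,c_j}+\operatorname{div}n(\xi_j). \tag{4}
$$

Let $\delta_j=w_{c_j}(\Delta_j)\ge0$, and apply $w_{c_j}$ to (4). The last term has non-negative width by Lemma 4.2. The divisor $\Delta_{j-1}$ is effective and fixed by $c_{j-1}$, so Lemma 4.1 applies to it. We obtain

$$
\delta_j+\delta_{j-2}\ \ge\ 2\,w_{c_j}(\Delta_{j-1})\ \ge\ 2\,\delta_{j-1}.
$$

Thus the sequence $(\delta_j)$ is convex. As $\delta_{-1}=\delta_0=0$, it is non-decreasing. But $\delta_m=0$, since $u$ is a unit of $k[G]$. Hence $\delta_1=0$.

By (4) with $j=1$, the effective divisor $\Delta_1$ dominates $\operatorname{div}n(\xi_1)$. So it dominates the divisor of the reduced numerator of $n(\xi_1)$, which therefore has $w_{c_1}=0$. By Lemma 4.2, $\xi_1\in c_1L$. Now $uc_1^{-1}$ is a unit of $k[G]$ that lies in $L$ or has a shorter factorization. By induction it is trivial, and so is $u$.

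Next suppose that $r\ne0$. The elements $y$ and $x^ry^s$ are conjugate to their inverses, and they generate a subgroup of finite index in $A$. So the polycyclic group $G_M$ has finite abelianization. By Corollary 2.5, it does not have unique products.

Finally, the displayed group is $G_M$ for $p=r=s=1$ and $q=0$. There $x=a^2=b^2$ is central and $y^{ab}=x^2y$. So the index-two subgroup $\langle x,y,ab\rangle$ is nilpotent. ∎

**Remark 4.7.** The hypothesis $ps\ne0$ cannot be dropped. For $p=s=0$ and $q=r=1$, the group $G_M$ is Promislow's group [Pro], in whose group algebra Gardam [Gar] found a non-trivial unit.

Torsion-free virtually nilpotent groups without unique products therefore occur on both sides of the unit conjecture. We do not know on which side the homotopy braid groups lie. Their group algebras have no zero divisors, by [Gra] and [KLM]. Corollary 2.7 shows that their units cannot be determined by means of orderings or unique products.
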